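\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Abelian fivefolds with infinite Chow groups\\ modulo every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\F{\mathbf{F}}
\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\KK{\overline{K}}
\def\Ab{\overline{A}}
\def\CHb{\overline{CH}{}}
\def\Ct{\widetilde{C}}
\def\an{\mathrm{an}}
\def\nr{\mathrm{nr}}
\def\HT{\mathrm{HT}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Griff}{Griff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

Totaro proved that $CH^2(A)/l$ is infinite for every prime number $l$
when $A$ is a very general principally polarized complex abelian 3-fold
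\cite{Totaro}. Schoen and Rosenschon--Srinivas had given examples for
restricted sets of primes \cite{Schoen, RS}. Since then, Diaz has treated
products of three or more very general elliptic curves \cite{Diaz}, and
Scavia the cube of the Fermat cubic over $\overline{\Q}$, for $l>5$
\cite{Scavia}. Such examples also yield infinite torsion in Griffiths groups
and higher Chow groups \cite{Schreieder, AZ}. As Colliot-Th\'el\`ene and
Schreieder point out \cite{CTS}, all these results rest on the work of Bloch
and Esnault \cite{BE}, in which the non-divisibility of a codimension-2 cycle
is deduced from its Abel--Jacobi invariant.

After dimension 3, the next dimension in which a very general abelian variety
is known to have large Griffiths groups is 5. Using Abel--Prym curves,
Fakhruddin showed that these groups have infinite rank in codimensions 3 and 4
\cite{Fakhruddin}. That says nothing modulo $l$, because the groups might be
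divisible. The Bloch--Esnault method cannot decide the matter: the cycles are
invariant under $-1$, so their Abel--Jacobi invariants are torsion.

We extend Totaro's theorem to dimension 5. {\it For a very general principally
polarized complex abelian $5$-fold $A$, the groups $CH^3(A)/l$ and $CH^4(A)/l$
are infinite for every prime number $l$, even after dividing the Chow groups
by their torsion} (Theorem \ref{main}). Here are two consequences of the
proof.

\begin{corollary}
\label{dominate}
Let $X$ be a smooth complex projective variety which maps onto a very general
principally polarized abelian $5$-fold; for example, $X$ may be a very general
abelian $5$-fold with a polarization of any type. Then $CH^i(X)/l$ and
$\Griff^i(X)/l$ are infinite for $i=3,4$ and every prime $l$.
\end{corollary}

\begin{corollary}
\label{even}
In every dimension $n\geq 4$, there is a smooth complex projective variety $X$
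whose odd Betti numbers are all zero and for which $CH^i(X)/l$ is infinite for
every prime $l$ and every $i$ with $3\leq i\leq n-1$.
\end{corollary}

So Chow groups modulo $l$ can be infinite when all the intermediate Jacobians
vanish.

The new ingredient is valid in every dimension $g$. For the geometric generic
abelian variety and $k<g$, the primitive part of $H^k(\Z/l^n)$ splits off from
unramified cohomology as a Galois module, up to a constant independent of $n$
(Theorem \ref{split}). Like Bloch and Esnault, we study an unramified class
through its reductions to characteristic $l$. But we have to compare all these
reductions with one another. That is done by a connectedness theorem for
arbitrary ramified covers of the moduli space (Theorem \ref{connected}), which
we deduce from Scholze's work on the Hodge--Tate period map. The splitting
allows us to detect non-divisibility by a Galois cohomology class of degree 2,
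in place of the Abel--Jacobi class in degree 1.

We do not settle the question for very general abelian varieties of dimension
4 or at least 6, nor for $CH^2$ in dimension 5. The argument uses the
splitting for $k=4$, which requires $g\geq 5$. It also uses that the general
abelian variety is a Prym variety, which requires $g\leq 5$.

\section{Moduli spaces}
\label{moduli}

Throughout, $l$ is a prime number. We give $\C$ an $l$-adic absolute value
$|\cdot|$ by choosing a field isomorphism $\C\cong\C_l$. We write $\O$ for the
valuation ring and $S^{\an}$ for the Berkovich space of a complex variety $S$.
Singular cohomology refers to the usual topology. Tate twists are trivialized
by the roots of unity $e^{2\pi i/N}$.

For a smooth projective variety $X$ over an algebraically closed field, let
$\CHb^i(X)$ be $CH^i(X)$ modulo torsion. Let
$$D^i(X)\subset CH^i(X)$$
be the inverse image of $\bigcap_n l^n\CHb^i(X)$. These subgroups are preserved
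by correspondences, and $CH^i(X)/D^i(X)$ is torsion-free. The algebraically
trivial classes form a divisible group, so they lie in $D^i(X)$.

Let $g\geq 2$ and $d=g(g+1)/2$, and let $\mathfrak{H}$ be the Siegel upper
half-space. For $N\geq 3$, the complex variety
$X(N)=\Gamma(N)\backslash\mathfrak{H}$ of dimension $d$ classifies principally
polarized abelian $g$-folds with symplectic level $N$ structure. Write $X^*(N)$
for its minimal compactification and $K(N)$ for its function field. Choose
$N_0\geq 3$ prime to $l$, and put
$$K=K(N_0),\qquad F=\bigcup_N K(N).$$
Let $\KK$ be an algebraic closure of $F$. Let $A$ be the universal abelian
variety over $K$, and let $\Ab=A_{\KK}$. For a variety $S$ over $X(N_0)$, we
write $A_S$ for the pullback of the universal family.

The Tate module $T=T_l\Ab$ has a unimodular symplectic form
$\langle\ ,\ \rangle$, and $\Gal(\KK/K)$ maps onto $Sp(T)$. We identify
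$H^k(\Ab,\Z_l)$ with the alternating $k$-forms on $T$. For $k\leq g$, let $\Pi$
be the projector onto the primitive part of $H^k$, with rational coefficients.
Its kernel consists of the forms that vanish on all isotropic $k$-tuples,
meaning $k$-tuples of pairwise orthogonal vectors.

We now describe the cycles, for $g=5$; they are those of \cite{Fakhruddin},
up to normalization. Let $\mathcal{R}$ be the stack of connected \'etale double
covers $\Ct\to C$, where $C$ is a stable curve of genus 6 and $\Ct$ is of
compact type. It is \'etale over $\overline{\mathcal{M}}_6$, hence smooth of
dimension $15$. If $\iota$ is the covering involution, the Prym variety
$P=(1-\iota)J(\Ct)$ is a principally polarized abelian 5-fold. The stack
$\mathcal{R}$ is irreducible, and by Wirtinger's theorem it dominates the
moduli space of such 5-folds \cite{Beauville}.

Let $S$ be a connected variety, \'etale over $\mathcal{R}$, with a level $N_0$
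structure on $P$. Then $S\to X(N_0)$ is dominant and generically finite, and
$P=A_S$. We embed $\C(S)$ in $\KK$ over $K$. On the smooth fibers, define
$$\psi\colon \Ct\to P,\qquad \psi(u)=2(u-\iota u).$$
The total space $\Ct_S$ is smooth, so this rational map to an abelian scheme
extends to an $S$-morphism $\Ct_S\to A_S$. It satisfies $\psi\iota=-\psi$.

Let $\lambda$ be the class of the rigidified Poincar\'e bundle on
$A_S\times_SA_S$. Its restriction $\theta$ to the diagonal represents twice the
polarization. We use the following component of the Fourier transform:
$$\Phi\colon CH^4(A_S)\to CH^3(A_S),\qquad
\Phi(u)=\mathrm{pr}_{2*}(\lambda^4\cdot \mathrm{pr}_1^*u).$$
Both $\theta$ and $\Phi$ are defined over $X(N_0)$. The {\it Abel--Prym cycle}
will mean
$$z=\Phi(\psi_*[\Ct_S])\in CH^3(A_S).$$
It is symmetric, that is, $[-1]^*z=z$.

\section{The Hodge--Tate period map}
\label{period}

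In this section and the next, $g\geq 2$ is arbitrary. A {\it model} is an
integral projective complex variety whose function field is a subfield of
$\KK$. Let
$$\B=\varprojlim_S S^{\an},$$
the limit over all models. This is a compact Hausdorff space which maps onto
each $S^{\an}$. Every automorphism of $\KK$ over $\C$ acts on it.

Each $c\in\KK$ defines a continuous function $x\mapsto |c|_x$ from $\B$ to
$[0,\infty]$. For $x\in\B$, the set $V_x=\{c:|c|_x\leq 1\}$ is a valuation ring
of $\KK$. It is henselian, and its residue field $\kappa_x$ is algebraically
closed of characteristic $l$. Let $C_x$ be the completion of the valued field
$\{|c|_x<\infty\}/\{|c|_x=0\}$. Then $\O_{C_x}$ is the $l$-adic completion of
$V_x$.

The universal abelian variety extends to a semi-abelian scheme over a toroidal
compactification which is proper over $\Z[1/N_0,\zeta_{N_0}]$
\cite[Theorem IV.6.7]{FC}. So $\Ab$ extends to a semi-abelian scheme $\G_x$
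over $V_x$. Let $G_x$ be its special fiber. The finite parts of the group
schemes $\G_x[l^n]$ form an $l$-divisible group $H_x$ over $V_x$, with special
fiber $G_x[l^\infty]$. Let $M_x$ be the Tate module of the multiplicative part
of $H_x$. We have direct summands
$$M_x\subset T_lH_x\subset T.$$

\begin{theorem}
\label{connected}
For every isotropic direct summand $I\subset T$ of rank $g-1$, the space
$\Sigma_I=\{x\in\B: I\subset M_x\}$ is connected.
\end{theorem}

We begin with two lemmas on rational functions, which are also used in section
\ref{unramified}. Let $V'_x\subset\KK(A)$ be the local ring of $\G_x$ at the
generic point of $G_x$.

\begin{lemma}
\label{gauss}
Every $f\in\KK(A)^*$ can be written as $cu$, with $c\in\KK^*$ and $u$ a unit of
$V'_x$. For fixed $f$, the number $|f|_x:=|c|_x$ is a continuous function of
$x\in\B$.
\end{lemma}

\begin{proof}
Cover the toroidal compactification by finitely many affine open sets $\Spec R$
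such that the semi-abelian scheme over $R$ has a basis of invariant 1-forms and
contains an affine open set $\Spec R'$ meeting every fiber. The closed sets
$\B_R=\{x:R\subset V_x\}$ cover $\B$, so we may work on one of them.

The $R$-algebra $R'$ is smooth with geometrically integral fibers. Hence it is
a direct summand of a free $R$-module \cite[Part I, Proposition 3.3.1]{RG}. A
nonzero element $b$ of $R'\otimes_R\KK$ therefore has finitely many nonzero
coordinates $c_i\in\KK$. Given $x$, choose $i_0$ with all $c_i/c_{i_0}$ in
$V_x$. Then $b/c_{i_0}$ lies in $R'\otimes_RV_x$ and is nonzero in
$R'\otimes_R\kappa_x$, so it is a unit of $V'_x$. Writing $f=b/b'$ proves the
first claim. If $b'$ has nonzero coordinates $c'_j$, then
$|f|_x=\max_i\min_j|c_i/c'_j|_x$, which is continuous.
\end{proof}

Let $m=l^n$, let $G$ be a semi-abelian variety over an algebraically closed
field $\kappa$, and let $\chi$ be a character of the group scheme $G[m]$. By
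Hilbert's Theorem 90 for the $G[m]$-torsor $[m]\colon G\to G$, there are
$h_\chi,f_\chi\in\kappa(G)^*$ with
$$h_\chi(u+a)=\chi(a)h_\chi(u)\ \text{ on }G\times G[m],\qquad
h_\chi^m=[m]^*f_\chi.$$
The class of $f_\chi$ in $\kappa(G)^*/m$ depends only on $\chi$, and is a
homomorphism in $\chi$. It is invariant under translations, since the
translates of $h_\chi$ satisfy the same identity as $h_\chi$. If $n>1$, then
$h_\chi^l=[l]^*h'$ for a function $h'$ attached to the restriction of $\chi$ to
$G[m/l]$. So the classes $f_\chi$ are compatible as $n$ varies.

An element $\chi$ of $T^\vee=\Hom(T,\Z_l)$ is a homomorphism
$\Ab[l^\infty]\to\mu_{l^\infty}$. It induces
$\chi_x\colon H_x\to\mu_{l^\infty}$ over $V_x$, because the Cartier dual of
$H_x[m]$ is finite over $V_x$. Let $\omega_x$ be the module of invariant
1-forms on $\G_x$. The conormal module of the origin in $H_x[m]$ is
$\omega_x/m$, and the {\it Hodge--Tate map} is
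$$\HT_x\colon T^\vee\to\omega_x\otimes\O_{C_x},\qquad
\chi\mapsto\chi_x^*(dt/t).$$

\begin{lemma}
\label{kummer}
Let $\chi\in T^\vee$. Form $h_\chi$ and $f_\chi$ on $\Ab$ at level $m$, scaling
$h_\chi$ by a constant so that it is a unit of $V'_x$. Then $f_\chi$ reduces to
the function on $G_x$ attached to $\chi_x|_{G_x[m]}$, and
$d\log h_\chi=\HT_x(\chi)$ in $\omega_x\otimes V'_x/m$.
\end{lemma}

\begin{proof}
Let $u\in\G_x(V'_x)$ be the tautological point. The map $a\mapsto u+a$ sends
the closed points of the finite flat $V'_x$-scheme $H_x[m]_{V'_x}$ to the
generic point of $G_x$. So $h_\chi(u+a)$ is a unit on that scheme. The identity
$h_\chi(u+a)=\chi_x(a)h_\chi(u)$ holds on the generic fiber, hence everywhere.
Reducing it modulo the maximal ideal gives the first statement.
Differentiating it at $a=0$ gives the second.
\end{proof}

Choose a symplectic basis $e_1,\ldots,e_g,e'_1,\ldots,e'_g$ of $T$. Let $LG$ be
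the Lagrangian Grassmannian of $T$, a smooth $\Z_l$-scheme of relative
dimension $d$. Each of the $2^g$ coordinate Lagrangians $J$ determines a
Pl\"ucker coordinate $s_J$, a section of $\O(1)$. We use the following results
of Scholze \cite[Proposition 3.3.1, Theorem 3.3.18, Lemma 2.1.1, and the proof
of Theorem 4.3.1]{Scholze}.

\begin{theorem}[Scholze]
\label{scholze}
There is a continuous $Sp(T\otimes\Q_l)$-equivariant map
$$\pi\colon\varprojlim_a X^*(N_0l^a)^{\an}\to LG_{\C}^{\an}$$
with the following properties.

(1) Away from the boundary, $\pi$ sends an abelian variety to its Hodge--Tate
filtration. This subspace is the image of the transpose of the Hodge--Tate map
of the semi-abelian model.

(2) For some $a$, the variety $X^*(N_0l^a)$ has a flat projective formal model
over $\O$, with an ample line bundle $\mathcal{L}$ and sections $\bar s_J$ of
$\mathcal{L}/l$, as follows. At every point $x$ of the tower with values in a
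complete valued field $C$, there is an isomorphism of $\O_C$-modules
$x^*\mathcal{L}\cong\pi(x)^*\O(1)$ taking each $\bar s_J$ to $s_J$ modulo $l$.
\end{theorem}

We also write $\pi$ for the induced map on $\B$. We need to know it over the
boundary as well; compare \cite[section 1]{PS}.

\begin{lemma}
\label{boundary}
For every $x\in\B$, the point $\pi(x)$ is represented by the image
$L_x\subset T\otimes C_x$ of the transpose of $\HT_x$. Moreover,
$T\cap L_x=M_x$.
\end{lemma}

\begin{proof}
For the $l$-divisible group $H=H_x\otimes\O_{C_x}$, the Hodge--Tate sequence
$$0\to \mathrm{Lie}(H)\otimes C_x\to T_lH\otimes C_x\to
\omega_{H^\vee}\otimes C_x\to 0$$
is exact \cite[Chapter II, Appendix C]{Fargues}. So $L_x$ has dimension $g$,
and $T\cap L_x$ consists of the elements of $T_lH$ whose dual homomorphism
$H^\vee\to\mu_{l^\infty}$ has derivative zero. Since $\O_{C_x}$ has
characteristic zero, these are the homomorphisms that vanish on the identity
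component of $H^\vee$. They form $M_x$.

On a closed set $\B_R$ as in Lemma \ref{gauss}, we can view $\HT_x$ as a
$g\times 2g$ matrix. By Lemma \ref{kummer}, for each $m$ this matrix is
congruent modulo $m$ to a matrix with entries in $\KK(A)$ that does not depend
on $x$. By Lemma \ref{gauss}, for every polynomial $p$ over $\O$ in the matrix
entries, $|p(\HT_x)|$ is a uniform limit of continuous functions of $x$. So
$x\mapsto L_x$ is a continuous map to the analytic Grassmannian. It agrees with
$\pi$ on the dense set of points not lying over the boundary, hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connected}]
Choose the basis so that $I=\langle e_1,\ldots,e_{g-1}\rangle$. The Lagrangians
containing $I$ form a line $\P_I\cong\P^1_{\Z_l}$ in $LG$. By Lemma
\ref{boundary}, $\Sigma_I=\pi^{-1}(\P_I^{\an})$.

We first cut out $\P_I$ by $d-1$ hyperplanes, using a standard device from the
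theory of straightening laws \cite[Chapter 5]{BV}. Decompose $LG$ into Schubert
cells $C_J$ for the flag given by $e_1,\ldots,e_g$. The closure of the unique
1-dimensional cell is $\P_I$. The coordinate $s_J$ vanishes nowhere on $C_J$,
and it vanishes identically on every other cell of dimension at most
$\dim C_J$. Therefore, over any field, the common zero set of the sections
$$\sigma_r=\sum_{\dim C_J=r}s_J\qquad(2\leq r\leq d)$$
is $\P_I$.

Take $a$ and $\mathcal{L}$ as in Theorem \ref{scholze}, and define
$\bar\sigma_r$ from the $\bar s_J$ by the same formula. Since $\mathcal{L}$ is
ample, there is an $e\geq 1$ such that the sections $\bar s_J^{\,e}$ and
$\bar\sigma_r^{\,e}$ lift to sections $E_J$ and $F_r$ of $\mathcal{L}^e$. On
the generic fiber these are algebraic, by GAGA. We use the norms given by the
integral models. Then $\max_J|E_J|=1$ everywhere. So the $E_J$ and $F_r$
together define a morphism from $X^*(N_0l^a)$ to a projective space, and it is
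finite by ampleness. Put
$$\Omega=\{L\in LG_{\C}^{\an}:|\sigma_r(L)|^e\leq|l|\text{ for all }r\}.$$
Then $\pi^{-1}(\Omega)$ is defined by the inequalities $|F_r|\leq |l|$.

We claim that $\pi^{-1}(\Omega)\subset\B$ is connected. It suffices to show,
for every model $S$ over $X^*(N_0l^a)$, that the compact set $W\subset S^{\an}$
defined by these inequalities is connected. Let $\mathbf{D}$ be the closed
polydisc of radius $|l|$ with coordinates $c_{rJ}$. Let $\widetilde{W}$ be the
closed analytic subspace of $S^{\an}\times\mathbf{D}$ given by
$$F_r=\sum_Jc_{rJ}E_J\qquad(2\leq r\leq d).$$
Its image in $S^{\an}$ is $W$, because $\max_J|E_J|=1$. Now $S$ is irreducible
and projective, and its image in projective space has dimension $d$. So over
any extension field, the inverse image in $S$ of any linear subspace of
codimension $d-1$ is nonempty and connected \cite[Theorem 2.1]{FL}. The same
holds for its analytification \cite[Theorem 3.4.8]{Berkovich}. Thus
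$\widetilde{W}\to\mathbf{D}$ is a surjection of compact Hausdorff spaces with
connected fibers and connected target. So $\widetilde{W}$ is connected, and the
claim follows.

Finally, we shrink $\Omega$ to the line by a Hecke operator at $l$. Let
$t\in Sp(T\otimes\Q_l)$ multiply $e_j$ by $l^{-1}$ and $e'_j$ by $l$ for $j<g$,
and fix $e_g$ and $e'_g$. Let $L\in\Omega$. All the $\sigma_r$ vanish on the
reduction of $L$, so that reduction contains the reduction of $I$. Hence, for
each $j<g$, $L$ contains a vector $e_j+w_j$ with $w_j$ an integral combination
of $e_g,e'_1,\ldots,e'_g$. For $n\geq 1$, the vector $l^nt^n(e_j+w_j)$ of
$t^nL$ is congruent to $e_j$ modulo $l^n$. So $t^nL$ lies in $\P_I$ modulo
$l^n$, and $|\sigma_r(t^nL)|\leq |l|^n$ for all $r$. Since $t$ preserves
$\P_I^{\an}$, we get
$$t\Omega\subset\Omega,\qquad \bigcap_n t^n\Omega=\P_I^{\an}.$$
The action of $t$ on the tower gives an automorphism of the field
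$\bigcup_aK(N_0l^a)$. Extend it to $\KK$. The resulting homeomorphism of $\B$
shows that every $\pi^{-1}(t^n\Omega)$ is homeomorphic to $\pi^{-1}(\Omega)$.
So $\Sigma_I$ is a decreasing intersection of compact connected sets, and
therefore connected.
\end{proof}

\section{Unramified cohomology}
\label{unramified}

Let $H^k_{\nr}(\Ab,\Z/m)$ be the subgroup of $H^k(\KK(A),\Z/m)$ of classes with
residue zero along every prime divisor of $\Ab$.

\begin{theorem}
\label{split}
Let $1\leq k<g$. There is a positive integer $c$, with $c\Pi$ integral, such
that for every $m=l^n$ there is a $\Gal(\KK/K)$-equivariant homomorphism
$$\rho\colon H^k_{\nr}(\Ab,\Z/m)\to H^k(\Ab,\Z/m)$$
whose composition with $H^k(\Ab,\Z/m)\to H^k_{\nr}(\Ab,\Z/m)$ is $c\Pi$.
\end{theorem}

For a semi-abelian variety $G$ over an algebraically closed field $\kappa$, let
$U^k_m(G)$ be the subgroup of the Milnor $K$-group $K^M_k(\kappa(G))/m$ fixed
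by all translations by $G(\kappa)$. Let $\Xi(G)$ be the free $\Z_l$-module
$\Hom(G[l^\infty],\mu_{l^\infty})$. Since $\{f,f\}=\{f,-1\}$ is zero modulo
$m$, the functions $f_\chi$ give a homomorphism
\begin{equation}
\label{symbol}
\Lambda^k\Xi(G)/m\to U^k_m(G),\qquad
\chi_1\wedge\cdots\wedge\chi_k\mapsto\{f_{\chi_1},\ldots,f_{\chi_k}\}.
\end{equation}

The norm residue theorem \cite{Voevodsky} identifies $K^M_k(\KK(A))/m$ with
$H^k(\KK(A),\Z/m)$. For $G=\Ab$, it identifies (\ref{symbol}) with the
restriction of $H^k(\Ab,\Z/m)$ to the generic point. We also have
$$H^k_{\nr}(\Ab,\Z/m)\subset U^k_m(\Ab).$$
Indeed, evaluation of an unramified class $\alpha$ at points gives a
homomorphism $CH_0(\Ab_E)\to H^k(E,\Z/m)$ for every extension field $E$ of
$\KK$ \cite{Merkurjev}. Take $E=\KK(A)$, with tautological point $\eta$. For
$a\in\Ab(\KK)$, the zero-cycle $[\eta+a]-[\eta]$ maps to the difference between
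the translate of $\alpha$ by $a$ and $\alpha$. This cycle is a translate of
$[a]-[0]$, so it is divisible by $m$, and the difference is zero.

\begin{lemma}
\label{charl}
If $\kappa$ has characteristic $l$, then {\rm(\ref{symbol})} is an isomorphism.
\end{lemma}

\begin{proof}
First let $m=l$. By the Bloch--Kato--Gabber theorem \cite[Theorem 2.1]{BK},
$d\log$ embeds $K_k^M(\kappa(G))/l$ in the closed rational $k$-forms fixed by
the Cartier operator $\mathcal{C}$. So $U^k_l(G)$ embeds in
$(\Lambda^k\omega)^{\mathcal{C}=1}$, where $\omega$ is the space of invariant
1-forms. The operator $\mathcal{C}$ is multiplicative. The space $\omega$ is
the direct sum of a part on which $\mathcal{C}$ is nilpotent and a part with a
basis of fixed vectors. Hence
$$(\Lambda^k\omega)^{\mathcal{C}=1}=\Lambda^k_{\F_l}(\omega^{\mathcal{C}=1}).$$
On $\omega$, $\mathcal{C}$ is dual to the $l$th power operation on the Lie
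algebra of $G$. So the dimension of $\omega^{\mathcal{C}=1}$ is the height of
the multiplicative part of $G[l^\infty]$, which is the rank of $\Xi(G)$. The
map $\chi\mapsto d\log f_\chi$ is injective on $\Xi(G)/l$: if $f_\chi=f^l$,
then $h_\chi=[l]^*f$, and so $\chi$ is trivial on $G[l]$. Thus
$\Xi(G)/l\cong\omega^{\mathcal{C}=1}$, which proves the case $m=l$.

The group $K_k^M(\kappa(G))$ has no $l$-torsion \cite{Izhboldin}. So there is
an exact sequence $0\to U^k_{m/l}(G)\to U^k_m(G)\to U^k_l(G)$, where the first
map is multiplication by $l$. The lemma follows by induction, on comparing this
with the corresponding short exact sequence for $\Lambda^k\Xi(G)$.
\end{proof}

For $x\in\B$, send a function $cu$ as in Lemma \ref{gauss} to the reduction of
$u$. Since $\KK^*$ and $\kappa_x^*$ are divisible, this defines a surjection
$\KK(A)^*/m\to\kappa_x(G_x)^*/m$. Its kernel is generated by the functions
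$1+f$ with $|f|_x<1$. It takes a Steinberg relation to a Steinberg relation, to
zero, or to a relation $\{u,-u\}=0$; and every Steinberg relation in
$\kappa_x(G_x)$ lifts. So we get a ring homomorphism
$$\mathrm{sp}_x\colon K^M_*(\KK(A))/m\to K^M_*(\kappa_x(G_x))/m$$
whose kernel is the ideal generated by the $\{1+f\}$ with $|f|_x<1$.

Every point of $G_x(\kappa_x)$ lifts to $\G_x(V_x)$, so $\mathrm{sp}_x$
preserves translation invariance. Also $\Xi(G_x)=\Hom(M_x,\Z_l)$. By Lemma
\ref{charl}, $\mathrm{sp}_x$ therefore induces
$$r_x\colon U^k_m(\Ab)\to\Hom(\Lambda^kM_x,\Z/m).$$
By Lemma \ref{kummer}, $r_x(\beta)=\beta|_{M_x}$ for $\beta\in H^k(\Ab,\Z/m)$.

A {\it Lagrangian} in $T$ will mean an isotropic direct summand of rank $g$.
Every Lagrangian is $M_x$ for some $x$. Indeed, $M_x$ is a Lagrangian when $x$
lies over an abelian variety with good ordinary reduction, and $\Gal(\KK/K)$
permutes the Lagrangians transitively.

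\begin{lemma}
\label{independent}
Let $k<g$, let $\alpha\in U^k_m(\Ab)$, and let $(v_1,\ldots,v_k)$ be an
isotropic $k$-tuple in $T$. Then $r_x(\alpha)(v_1,\ldots,v_k)$ is the same for
all $x$ such that $M_x$ is a Lagrangian containing the $v_j$.
\end{lemma}

\begin{proof}
Given any $x\in\B$, choose $\beta\in H^k(\Ab,\Z/m)$ with
$\beta|_{M_x}=r_x(\alpha)$. Then $\mathrm{sp}_x(\alpha-\beta)=0$. So
$\alpha-\beta$ lies in the ideal generated by finitely many elements
$\{1+f_j\}$ with $|f_j|_x<1$. By Lemma \ref{gauss}, these inequalities hold at
all $x'$ near $x$, and then $r_{x'}(\alpha)=\beta|_{M_{x'}}$. It follows that
$x\mapsto r_x(\alpha)|_I$ is locally constant on $\Sigma_I$, for every
isotropic summand $I$ of rank $g-1$. By Theorem \ref{connected}, it is
constant.

This proves the lemma for two points whose Lagrangians share a summand of rank
$g-1$ containing the $v_j$. Since $k<g$, that includes the case of equal
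Lagrangians. In general, let $L\neq L'$ be Lagrangians containing the $v_j$,
and choose $w\in L'\setminus L$. The saturation of $(L\cap w^\perp)+\Z_lw$ is a
Lagrangian that shares such a summand with $L$. It meets $L'$ in a summand of
larger rank than $L$ does, and we conclude by induction.
\end{proof}

Let $\Lambda$ be the $\Z_l$-module generated by symbols $[v_1,\ldots,v_k]$, one
for each isotropic $k$-tuple in $T$, with the relations that make the symbol
alternating and $\Z_l$-multilinear on each Lagrangian. Let
$p\colon\Lambda\to\Lambda^kT$ be the natural map. Related questions over a
field arise in the study of embeddings of symplectic Grassmannians \cite{Blok}.

\begin{lemma}
\label{linear}
Let $1\leq k<g$. There are a positive integer $c$ and an $Sp(T)$-equivariant
linear map $q\colon\Lambda^kT\to\Lambda$ such that $pq$ is the transpose of
$c\Pi$.
\end{lemma}

\begin{proof}
Let $v_2,\ldots,v_k$ be a basis of an isotropic summand $I_0$. For
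$u\in I_0^\perp$, put $\phi(u)=[u,v_2,\ldots,v_k]$. We claim that $2\phi$ is
linear. The function $\phi$ commutes with scalars, vanishes on $I_0$, and is
additive on orthogonal pairs. The module $I_0^\perp$ is the orthogonal sum of
$I_0$ and $g-k+1\geq 2$ hyperbolic planes. So it suffices to show that
$$b(u,w)=\phi(u+w)-\phi(u)-\phi(w)$$
is killed by 2 when $u$ and $w$ lie in one of these planes. Choose $u',w'$ in
another of the planes with $\langle u',w'\rangle=-\langle u,w\rangle$. Then
$u+u'$ is orthogonal to $w+w'$, which gives $b(u,w)=-b(u',w')$. The same
$u',w'$ work for $-u,-w$. So $b(u,w)=b(-u,-w)=-b(u,w)$, proving the claim.

The module $\Lambda$ is generated by the symbols $[v_1,\ldots,v_k]$ in which
the $v_j$ are a basis of an isotropic summand. These symbols form a single
$Sp(T)$-orbit. For $w\in T$ and $a\in\Z_l$, let $\tau_w(a)$ be the transvection
$u\mapsto u+a\langle u,w\rangle w$. Given $w$ and one of our generators, we can
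change the basis of the summand so that $v_2,\ldots,v_k$ are orthogonal to $w$.
The claim then shows that
\begin{equation}
\label{affine}
\tau_w(a)=1+a(\tau_w(1)-1)\quad\text{on }2\Lambda.
\end{equation}
Choose $w_1,\ldots,w_s$ such that the operators $\langle\,\cdot\,,w_j\rangle w_j$
form a basis of the Lie algebra $\mathfrak{sp}(T\otimes\Q_l)$. The map
$(a_1,\ldots,a_s)\mapsto\tau_{w_1}(a_1)\cdots\tau_{w_s}(a_s)$ is a chart on a
neighborhood of 1 in $Sp(T)$, and finitely many translates of this neighborhood
cover $Sp(T)$. By (\ref{affine}), the action on $2\Lambda$ is polynomial in
this chart. Hence $2\Lambda$ is a finitely generated $\Z_l$-module on which
$Sp(T)$ acts continuously.

So $\Lambda\otimes\Q_l$ is a finite-dimensional continuous representation of
$Sp(T)$. It is semisimple, because $Sp(T)$ is compact with semisimple Lie
algebra. The map $p$ takes it onto the image of the transpose of $\Pi$. So that
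transpose lifts to an equivariant map
$q_0\colon\Lambda^kT\to\Lambda\otimes\Q_l$. For large $j$, the submodule
$2l^j\Lambda$ of $\Lambda$ is torsion-free, and so it maps isomorphically to a
lattice in $\Lambda\otimes\Q_l$. A multiple $cq_0$ takes values in this
lattice, and that gives $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Let $\alpha$ be an unramified class. By Lemma \ref{independent}, the forms
$r_x(\alpha)$ define a linear map $r(\alpha)\colon\Lambda\to\Z/m$. It is
additive in $\alpha$. It is equivariant for $\Gal(\KK/K)$, which acts
compatibly on $\B$, $T$ and $\KK(A)$. If $\alpha$ comes from
$\beta\in H^k(\Ab,\Z/m)$, then $r(\alpha)=\beta\circ p$. So
$\rho(\alpha)=r(\alpha)\circ q$ has the required properties.
\end{proof}

\section{The Abel--Prym cycle is not divisible}
\label{cycle}

From now on $g=5$, and $c$ is the constant of Theorem \ref{split} for $k=4$.
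The next lemma is a Galois descent argument in the spirit of \cite{BE}, one
degree higher.

\begin{lemma}
\label{descent}
Let $E\subset\KK$ be a finite extension of $K$. Let $w\in CH^3(A_E)$ be a
symmetric class which becomes divisible by $m$ in $CH^3(\Ab)$. Suppose that its
class in $H^6(A_E,\Z/m)$ lies in the second step of the Hochschild--Serre
filtration and is represented by $\gamma\in H^2(E,H^4(\Ab,\Z/m))$. Then
$4(c\Pi)\gamma=0$.
\end{lemma}

\begin{proof}
By Theorem \ref{split}, it suffices to show that $4\gamma$ maps to zero in
$H^2(E,H^4_{\nr}(\Ab))$. (We omit the coefficients $\Z/m$.)

Represent $w$ by a cycle. There is a symmetric closed subset $W\subset A_E$ of
codimension 2 which supports this cycle, and such that the cycle is divisible
by $m$ in $CH_2(W_{\KK})$. Let $U=A_E\setminus W$. Take an injective resolution
of $\Z/m$ by $\{\pm1\}$-equivariant \'etale sheaves on $A_E$. It gives an exact
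sequence
$$0\to C_W\to C_A\to C_U\to 0$$
of complexes of discrete $\Gal(\KK/E)$-modules with an action of $[-1]^*$.
These complexes compute $H^*_W(\Ab)$, $H^*(\Ab)$ and $H^*(U_{\KK})$. Their
Galois hypercohomology gives the corresponding groups over $E$.

The class of the cycle in $H^6_W(A_E)=H^6(E,C_W)$ vanishes in $H^6_W(\Ab)$. So
it lifts to a class $\zeta\in H^6(E,\tau_{\leq 5}C_W)$. For a complex $C$,
write $C'$ for the subcomplex $\cdots\to C^3\to C^4\to dC^4\to 0$, which is
quasi-isomorphic to $\tau_{\leq 4}C$. Since $[-1]^*$ acts by $-1$ on
$H^5(\Ab)$, the operator $1+[-1]^*$ maps $\tau_{\leq 5}C_W$ into
$C_W\cap C'_A$. Therefore $(1+[-1]^*)\zeta$ defines a class
$\xi\in H^6(E,C'_A)$ which lifts the class of $2w$ and maps to zero in
$H^6(E,C'_U)$.

The image $\bar\xi$ of $\xi$ in $H^2(E,H^4(\Ab))$ thus maps to zero in
$H^2(E,H^4(U_{\KK}))$. As $W$ has codimension 2, it also maps to zero in
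$H^2(E,H^4_{\nr}(\Ab))$. Both $\bar\xi$ and $2\gamma$ represent the class of
$2w$, so they differ by an element of the image of
$$d_2\colon H^0(E,H^5(\Ab))\to H^2(E,H^4(\Ab)).$$
That image is killed by 2, because $[-1]^*$ acts by $-1$ on the source and by
$1$ on the target. So $4\gamma=2\bar\xi$.
\end{proof}

Let $f\colon P\to S$ be a principally polarized abelian scheme of relative
dimension 5 over a smooth connected complex variety. The eigenspaces of $[2]^*$
split the Leray filtration:
$$H^6(P,\Q)=\bigoplus_jH^{6-j}(S,R^jf_*\Q),$$
where $[2]^*$ acts by $2^j$ on the $j$th summand. For $w\in CH^3(P)$, let
$$\delta(w)\in H^2(S,R^4f_*\Q)$$
be the image under $\Pi$ of the component $j=4$ of the class of $w$. This
commutes with base change. Call a class in $H^2(S,R^4f_*\Q)$ {\it negligible}
if all its rational multiples map to zero in the Galois cohomology group
$H^2(\C(S),R^4f_*(\Q_l/\Z_l))$. The negligible classes form a $\Q$-vector
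space.

\begin{lemma}
\label{criterion}
Let $S$ be a smooth connected variety, dominant and generically finite over
$X(N_0)$, with $\C(S)$ embedded in $\KK$ over $K$. If $w\in CH^3(A_S)$ maps into
$D^3(\Ab)$, then $\delta(w)$ is negligible.
\end{lemma}

\begin{proof}
Replace $w$ by a positive multiple of
$$(1+[-1]^*)\prod_{0\leq j\leq 6,\ j\neq 4}([2]^*-2^j)\,w.$$
This preserves the hypothesis and multiplies $\delta(w)$ by a nonzero integer.
So we may assume that $w$ is symmetric and that its integral cohomology class
lies in the second step of the Leray filtration. Let
$\gamma\in H^2(S,R^4f_*\Z)$ represent it; then $\delta(w)=\Pi\gamma$.

Let $n\geq 0$. Over $\KK$, the class $w$ is divisible by $l^n$ modulo torsion.
So $l^aw$ is divisible by $l^{n+a}$ for some $a$. By Lemma \ref{descent},
$4(c\Pi)l^a\gamma$ is zero in $H^2(\C(S),H^4(\Ab,\Z/l^{n+a}))$. Embedding
$\Z/l^{n+a}$ in $\Q_l/\Z_l$, we find that $4cl^{-n}\delta(w)$ maps to zero in
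$H^2(\C(S),H^4(\Ab,\Q_l/\Z_l))$. This holds for all $n$, and integers prime to
$l$ act invertibly on that group. So $\delta(w)$ is negligible.
\end{proof}

\begin{lemma}
\label{pullback}
Let $S'\to S$ be a morphism of smooth connected varieties. The pullback of a
negligible class is negligible. If the morphism is dominant and generically
finite, then a class with negligible pullback is negligible.
\end{lemma}

\begin{proof}
The second statement follows by corestriction. For the first, it suffices to
show that an \'etale cohomology class on $S$, with locally constant torsion
coefficients, which vanishes at the generic point vanishes at every point of
the scheme $S$. A regular system of parameters reduces this to the same
statement for a discrete valuation ring, and completion reduces it to
$\kappa[[t]]$ with $\kappa\supset\C$. In that case it holds because
$\bigcup_n\kappa((t^{1/n}))$ has the same absolute Galois group as $\kappa$.
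\end{proof}

We now evaluate $\delta$ on the cycle $z$ of section \ref{moduli}. As in
\cite{Fakhruddin}, this is done by degenerating to reducible curves.

\begin{lemma}
\label{nonzero}
For a suitable variety $S$ as in section \ref{moduli}, neither $\delta(z)$ nor
$\delta(\Phi(\theta z))$ is negligible. In particular, $z$ is nonzero in
$\CHb^3(\Ab)/l^n$ for some $n$.
\end{lemma}

\begin{proof}
Let $\Ct_0\to C_0$ be a connected \'etale double cover of a smooth curve of
genus 4. Let $P_0$ be its Prym 3-fold, with the map
$\psi_0(u)=2(u-\iota u)$. Let $E_1$ and $E_2$ be elliptic curves, with
$\Hom(J(\Ct_0),E_1)=0$. Put $B=\Ct_0\times E_1$.

For $(p_1,p_2)\in B$ with $p_2\neq 0$, attach the origin of $E_1$ to the image
of $p_1$ in $C_0$, and attach the origin of $E_2$ to $p_2\in E_1$. This gives a
stable curve of genus 6. It has an \'etale double cover made of $\Ct_0$ and two
copies of the chain $E_1\cup E_2$, attached at $p_1$ and $\iota p_1$. We obtain
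a map from a dense open subset of $B$ to $\mathcal{R}$. Its Prym variety is the
constant polarized product $P=P_0\times E_1\times E_2$. Choose $S$ so that its
image in $\mathcal{R}$ meets the image of this map. The map then lifts to
$B'\to S$ for some connected variety $B'$ \'etale over $B$.

For smooth points $u,u'$ on the same component of a fiber, we have
$\psi(u)-\psi(u')=2(1-\iota)(u-u')$, by specialization from the smooth fibers.
Together with $\psi\iota=-\psi$, this determines $\psi$ over $B'$ up to
translation by a constant 2-torsion point. Such a translation does not change
cohomology classes, and we ignore it. Then
$$\psi(u)=\begin{cases}
(\psi_0(u),0,0)&\text{on }\Ct_0,\\
(\psi_0(p_1),2u,0)&\text{on the first copy of }E_1,\\
(\psi_0(p_1),2p_2,2u)&\text{on the first copy of }E_2,
\end{cases}$$
and $\psi$ is the negative of this on the second copies. These formulas define
a cycle $y$ on all of $B\times P$. By Lemma \ref{pullback}, it suffices to show
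that $\delta(\Phi(y))$ and $\delta(\Phi(\theta\Phi(y)))$ are not negligible on
$B$. The second class is a nonzero multiple of the first. Indeed,
$u\mapsto\Phi(\theta u)$ is an automorphism of $H^4(P,\Q)$ that commutes with
the symplectic group, so it acts by a nonzero scalar on the primitive part.

Choose a symplectic basis $a_j,b_j$ of $H_1(P,\Q)$, with $j=1$ for $E_1$, $j=2$
for $E_2$, and $j=3,4,5$ for $P_0$. Choose $\epsilon\in H_1(\Ct_0,\Q)$ with
$\psi_{0*}\epsilon=a_3$. Apply $y$, as a correspondence, to
$\epsilon\times a_1\in H_2(B,\Q)$. The components that do not depend on $p_2$
contribute zero. The two copies of $E_2$ contribute equally, since $-1$ acts
trivially on $H_4(P)$. The result is
$$\pm16\;a_3\wedge a_1\wedge a_2\wedge b_2\in H_4(P,\Q).$$
The map $\Phi\colon H_4(P,\Q)\to H^4(P,\Q)$ is $\pm 4!$ times the isomorphism
given by the symplectic form. The resulting 4-form is nonzero on the isotropic
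4-tuple
$$(b_3,\ b_1,\ a_2+a_4,\ b_2-b_4),$$
so its primitive part is nonzero. Thus $\delta(\Phi(y))$ has a nonzero
K\"unneth component in $H^1(\Ct_0)\otimes H^1(E_1)\otimes H^4(P)$. By the
choice of $E_1$, it does not lie in $NS(B)\otimes H^4(P,\Q)$.

The Brauer group of $B$ injects into that of $\C(B)$. By the Kummer sequence,
$(H^2(B,\Z)/NS(B))\otimes\Q_l/\Z_l$ therefore injects into
$H^2(\C(B),\Q_l/\Z_l)$. So $l^{-n}\delta(\Phi(y))$ is nonzero at the generic
point of $B$ for large $n$, and $\delta(\Phi(y))$ is not negligible. The last
statement of the lemma follows from Lemma \ref{criterion}.
\end{proof}

\section{Isogenies}

In the following theorem, {\it very general} can be taken to mean that the
moduli point lies on no proper closed subvariety of the moduli space defined
over $\Q$.

\begin{theorem}
\label{main}
For a very general principally polarized complex abelian $5$-fold $A_0$ and
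every prime number $l$, the groups $\CHb^3(A_0)/l$ and $\CHb^4(A_0)/l$ are
infinite. In particular, $CH^3(A_0)/l$ and $CH^4(A_0)/l$ are infinite.
\end{theorem}

Both $A_0$ and $\Ab$ come by base change from the geometric generic abelian
5-fold over $\Q$. The fields $\C$ and $\KK$ are algebraically closed and have
the same transcendence degree over its countable base field. So some
isomorphism $\C\cong\KK$ carries $A_0$ to $\Ab$, and we can work with $\Ab$.

We use Nori's method of moving a cycle by isogenies \cite{Nori}, as in
\cite{Fakhruddin, RS, Totaro, Diaz}. Let
$$Q^i=(CH^i(\Ab)/D^i(\Ab))\otimes\Q.$$
Let $Q^3_+$ be the part of $Q^3$ fixed by $[-1]^*$, and let
$Q=\theta\cdot Q^3_+\subset Q^4$. The group $\Gal(\KK/K)$ acts on these spaces,
and every vector has an open stabilizer.

\begin{lemma}
\label{moves}
No open subgroup of $\Gal(\KK/K)$ acts trivially on $Q$.
\end{lemma}

\begin{proof}
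We first show that $\Gal(\KK/F)$ does not fix $\theta z\in Q$. Suppose that it
does. Then it fixes the image of $w=\Phi(\theta z)$ in $Q^3$. So does
$\Gal(\KK/K(N))$ for some multiple $N$ of $N_0$, since stabilizers are open.
Replacing $S$ by a finite \'etale cover, we may assume that $E=\C(S)$ contains
$K(N)$ and that $S$ maps to $X(N)$. By Lemmas \ref{pullback} and \ref{nonzero},
$\delta(w)$ is not negligible.

Push $w$ forward from $A_E$ to $A_{K(N)}$, and extend the result to a class
$w'$ on $A_{X(N)}$. Over $\KK$, $w'$ is a sum of $[E:K(N)]$ conjugates of $w$.
So $w'-[E:K(N)]w$ maps into $D^3(\Ab)$. By Lemma \ref{criterion},
$\delta(w'_S)-[E:K(N)]\delta(w)$ is negligible. But $\delta(w')=0$, by Borel's
vanishing theorem: for $g\geq3$, a subgroup of finite index in $Sp(2g,\Z)$ has
no cohomology in degrees less than $g$ with coefficients in a nontrivial
irreducible algebraic representation \cite{Borel},
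\cite[Theorem 2]{Tshishiku}. So $\delta(w)$ is negligible, a contradiction.

Now suppose that an open subgroup of $\Gal(\KK/K)$ acts trivially on $Q$. The
kernel of the action of $\Gal(\KK/F)$ then defines a finite Galois extension
$F_1$ of $F$. We have just shown that $F_1\neq F$.

Each $\gamma\in Sp(10,\Q)$ acts on $\mathfrak{H}$ and on $F$. There is an
isogeny between $A_F$ and $\gamma^*A_F$, defined over $F$, which respects the
polarizations up to a multiple. Pullback by an isogeny is bijective on rational
Chow groups modulo $D^*$, since translations act trivially modulo algebraic
equivalence. Extend $\gamma$ to an automorphism $\tilde\gamma$ of $\KK$.
Together with the isogeny, it gives an automorphism of $Q$ that intertwines the
actions of $\sigma$ and $\tilde\gamma\sigma\tilde\gamma^{-1}$, for
$\sigma\in\Gal(\KK/F)$. Hence $\tilde\gamma F_1=F_1$.

Write $F_1=F\otimes_{K(N)}K_1$ for some $N$ and some finite extension $K_1$ of
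$K(N)$. Let $X_1$ be the normalization of $X(N)$ in $K_1$. Let
$\Delta\subset\mathfrak{H}$ be the inverse image of the locus over which
$X_1\to X(N)$ is not \'etale. Since the maps between the varieties $X(N)$ are
\'etale, $\Delta$ depends only on the extension $F_1/F$. So it is a proper
closed subset stable under $Sp(10,\Q)$. All orbits of this group in
$\mathfrak{H}$ are dense, so $\Delta$ is empty. Thus $X_1$ corresponds to a
subgroup of finite index in $\Gamma(N)$. By the congruence subgroup theorem
\cite{BMS}, $K_1\subset F$. This contradicts $F_1\neq F$.
\end{proof}

\begin{lemma}
\label{infinite}
Let $X$ be a smooth projective variety over $\KK$. Suppose that a
correspondence gives a map $CH^i(X)\otimes\Q\to Q^4$ whose image contains $Q$.
Then $\CHb^i(X)/l$ is infinite.
\end{lemma}

\begin{proof}
Suppose that finitely many cycles generate $\CHb^i(X)/l$. Then they generate
$\CHb^i(X)/l^n$ for every $n$. Choose a finite extension $E$ of $K$ over which
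$X$, the correspondence and these cycles are defined. The group $\Gal(\KK/E)$
acts trivially on every $\CHb^i(X)/l^n$, hence on $CH^i(X)/D^i(X)$, hence on
$Q$. This contradicts Lemma \ref{moves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{infinite} to $X=\Ab$. For $i=4$ use the identity, and for
$i=3$ use multiplication by $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dominate}]
Let $f\colon X\to\Ab$ be surjective, and let $h$ be an ample class on $X$. The
map $u\mapsto f_*(h^{\dim X-5}u)$ from $CH^i(X)\otimes\Q$ to
$CH^i(\Ab)\otimes\Q$ is surjective, since its composition with $f^*$ is
multiplication by a positive integer. So Lemma \ref{infinite} applies for
$i=3,4$. The statement on Griffiths groups follows, because the algebraically
trivial cycles form a divisible group and cycles modulo homological equivalence
form a finitely generated group.
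\end{proof}

\begin{proof}[Proof of Corollary \ref{even}]
Let $Z\subset\Ab$ be the inverse image of a general hyperplane section $Y$ of
$\Ab/\pm1$. Then $Z$ is a smooth ample divisor containing no 2-torsion point,
and $Y=Z/\pm1$ is a smooth 4-fold. By the Lefschetz hyperplane theorem, $-1$
acts by $-1$ on $H^1(Z)$ and $H^3(Z)$. By Poincar\'e duality, all the odd Betti
numbers of $Y$ are therefore zero.

Consider the map $CH^3(Y)\to CH^3(Z)\to CH^4(\Ab)$ given by pullback and
pushforward. Its image contains $2[Z]\cdot u$ for every symmetric
$u\in CH^3(\Ab)$. Since $\Ab$ has Picard number 1, $[Z]$ is a nonzero rational
multiple of $\theta$ modulo algebraic equivalence. By Lemma \ref{infinite},
$CH^3(Y)/l$ is infinite. The construction of $Y$ does not depend on $l$. By the
projective bundle formula, $X=Y\times\P^{n-4}$ has the required properties.
\end{proof}

\begin{thebibliography}{99}
\small

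\bibitem{AZ} T.~Alexandrou and L.~Zhou. Torsion higher Chow cycles modulo
$\ell$. arXiv:2503.20004.

\bibitem{BMS} H.~Bass, J.~Milnor, and J.-P.~Serre. Solution of the congruence
subgroup problem for $SL_n$ ($n\geq3$) and $Sp_{2n}$ ($n\geq2$).
{\it Publ.\ Math.\ IHES} {\bf 33} (1967), 59--137.

\bibitem{Beauville} A.~Beauville. Prym varieties and the Schottky problem.
{\it Invent.\ Math.} {\bf 41} (1977), 149--196.

\bibitem{Berkovich} V.~Berkovich. {\it Spectral theory and analytic geometry
over non-Archimedean fields.} Amer.\ Math.\ Soc.\ (1990).

\bibitem{BE} S.~Bloch and H.~Esnault. The coniveau filtration and
non-divisibility for algebraic cycles. {\it Math.\ Ann.} {\bf 304} (1996),
303--314.

\bibitem{BK} S.~Bloch and K.~Kato. $p$-adic \'etale cohomology.
{\it Publ.\ Math.\ IHES} {\bf 63} (1986), 107--152.

\bibitem{Blok} R.~Blok. The generating rank of the symplectic grassmannians:
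hyperbolic and isotropic geometry. {\it European J.\ Combin.} {\bf 28} (2007).

\bibitem{Borel} A.~Borel. Stable real cohomology of arithmetic groups II.
{\it Manifolds and Lie groups}, 21--55. Birkh\"auser (1981).

\bibitem{BV} W.~Bruns and U.~Vetter. {\it Determinantal rings.} Lecture Notes
in Math.\ 1327, Springer (1988).

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and S.~Schreieder. Divisibility
phenomena in motivic Bloch--Ogus theory. arXiv:2605.22494.

\bibitem{Diaz} H.~Diaz. Nondivisible cycles on products of very general Abelian
varieties. {\it J.\ Algebraic Geom.} {\bf 30} (2021), 407--432.

\bibitem{Fakhruddin} N.~Fakhruddin. Algebraic cycles on generic Abelian
varieties. {\it Compositio Math.} {\bf 100} (1996), 101--119.

\bibitem{FC} G.~Faltings and C.-L.~Chai. {\it Degeneration of abelian
varieties.} Springer (1990).

\bibitem{Fargues} L.~Fargues. L'isomorphisme entre les tours de Lubin-Tate et
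de Drinfeld et applications cohomologiques. In {\it Progr.\ Math.} 262,
Birkh\"auser (2008).

\bibitem{FL} W.~Fulton and R.~Lazarsfeld. Connectivity and its applications in
algebraic geometry. In {\it Lecture Notes in Math.} 862, 26--92. Springer
(1981).

\bibitem{Izhboldin} O.~Izhboldin. On $p$-torsion in $K^M_*$ for fields of
characteristic $p$. {\it Adv.\ Soviet Math.} {\bf 4} (1991), 129--144.

\bibitem{Merkurjev} A.~Merkurjev. Unramified elements in cycle modules.
{\it J.\ London Math.\ Soc.} {\bf 78} (2008), 51--64.

\bibitem{Nori} M.~Nori. Cycles on the generic abelian threefold.
{\it Proc.\ Indian Acad.\ Sci.\ Math.\ Sci.} {\bf 99} (1989), 191--196.

\bibitem{PS} V.~Pilloni and B.~Stroh. Cohomologie coh\'erente et
repr\'esentations galoisiennes. {\it Ann.\ Math.\ Qu\'ebec} {\bf 40} (2016),
167--202.

\bibitem{RG} M.~Raynaud and L.~Gruson. Crit\`eres de platitude et de
projectivit\'e. {\it Invent.\ Math.} {\bf 13} (1971), 1--89.

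\bibitem{RS} A.~Rosenschon and V.~Srinivas. The Griffiths group of the generic
abelian 3-fold. {\it Cycles, motives and Shimura varieties}, 449--467. Tata
Institute (2010).

\bibitem{Scavia} F.~Scavia. Varieties over $\overline{\Q}$ with infinite Chow
groups modulo almost all primes. arXiv:2307.05729.

\bibitem{Schoen} C.~Schoen. Complex varieties for which the Chow group mod $n$
is not finite. {\it J.\ Algebraic Geom.} {\bf 11} (2002), 41--100.

\bibitem{Scholze} P.~Scholze. On torsion in the cohomology of locally symmetric
varieties. {\it Ann.\ of Math.} {\bf 182} (2015), 945--1066.

\bibitem{Schreieder} S.~Schreieder. Infinite torsion in Griffiths groups.
{\it J.\ Eur.\ Math.\ Soc.} {\bf 27} (2025).

\bibitem{Totaro} B.~Totaro. Complex varieties with infinite Chow groups modulo
2. {\it Ann.\ of Math.} {\bf 183} (2016), 363--375.

\bibitem{Tshishiku} B.~Tshishiku. Borel's stable range for the cohomology of
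arithmetic groups. {\it J.\ Lie Theory} {\bf 29} (2019); arXiv:1904.04902.

\bibitem{Voevodsky} V.~Voevodsky. On motivic cohomology with
$\Z/l$-coefficients. {\it Ann.\ of Math.} {\bf 174} (2011), 401--438.

\end{thebibliography}
\end{document}
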